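\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\Kak}{\mathcal{K}_\delta}
\newcommand{\Nik}{\mathcal{N}_\delta}
\providecommand{\ab}[1]{\vert #1\vert}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\theoremstyle{plain}
\newtheorem{teo}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\begin{document}
\title{The Kakeya maximal problem in fractional dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that the Kakeya maximal inequality holds in every real dimension $\beta$. For any $(\beta-1)$-dimensional measure on the directions in $\R^n$, the Kakeya maximal operator has norm $O(\delta^{1-n/\beta-\varepsilon})$ on $L^\beta$, and this gives the optimal exponent on every $L^p$. The same holds for the Nikodym operator and any $\beta$-dimensional measure. Both follow from a counting theorem for points near lines whose constants do not depend on $n$.
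\end{abstract}
\maketitle

\section{Introduction}

The joints problem was solved by Guth and Katz \cite{GK} in $\R^3$, and by Quilodr\'an \cite{Qu} and Kaplan, Sharir and Shustin \cite{KSS} in $\R^n$. The key lemma of \cite{Qu}, like Dvir's theorem \cite{Dv}, says that a set having $m$ points on each line of a sufficiently spread out family has $\gtrsim m^n$ points. The Kakeya and Nikodym maximal conjectures make the same assertion when incidences hold only up to an error $\delta$. They were proved in the plane by C\'ordoba \cite{Co} and, after the work of Wang and Zahl \cite{WZ}, in $\R^3$ by OpenAI \cite{OA}.

Here we ask what replaces the exponent $n$ when the lines sweep out a fractal, for instance when their directions lie in a Cantor set. Maximal functions of this kind were studied in the plane by Mitsis \cite{Mi}. We prove that if the lines pass through all the points of a $\beta$-dimensional set, then the bound is $m^\beta$, up to a factor $\delta^\varepsilon$. This holds for every real $\beta\geq1$, whatever the shape of the set and the dimension of the space. A model over finite fields is the closure theorem of Nie and Wang \cite{NW}.

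Our proof follows the plan of the polynomial method. A polynomial of degree $\lesssim N^{1/n}$ vanishing at $N$ points is replaced by a plurisubharmonic function of quaternionic variables which is negative near the points and small on average. For $\beta=D/r$ we take the product of $r$ copies of the configuration and project it at random to $\R^D$. Lines with $m$ points become $r$-planes carrying $m\times\dots\times m$ grids. The main point is that such a grid controls the auxiliary function on its plane as well as $m$ points control it on a line. This is an analog of the Schwartz--Zippel lemma, and of the product property of extremal functions in complex analysis \cite{EP}. The only substantial result we quote is Alesker's solution of the quaternionic Monge--Amp\`ere equation in a ball \cite{Al}. The choice of auxiliary function was inspired by Arsovski's proof of the $p$-adic Kakeya conjecture \cite{Ar}.

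The quaternionic Monge--Amp\`ere equation has already been used in this subject, in OpenAI's proof of the local smoothing conjecture; see the account by X.~Wang \cite{Wa}, and see \cite{En} for the view of Monge--Amp\`ere equations as a form of the polynomial method. Local smoothing implies the classical maximal conjectures (see \cite{Ta}), and we claim no priority for integer $\beta$, although our argument covers that case without using these works. Our contribution is the estimate for grids and the sharp bound for non-integer $\beta$.

\section{The main result}

Let $0<\delta\leq1/2$. A tube is the open $\delta$-neighborhood of a unit segment in $\R^n$, $n\geq2$. The Kakeya and Nikodym maximal functions are
\[
\Kak f(\omega)=\sup_{\mathbf T\parallel\omega}\frac1{\vol(\mathbf T)}\int_{\mathbf T}\ab f,
\qquad
\Nik f(x)=\sup_{\mathbf T\ni x}\frac1{\vol(\mathbf T)}\int_{\mathbf T}\ab f,
\]
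where $\omega\in S^{n-1}$, $x\in\R^n$ and $\mathbf T$ ranges over tubes. We call a Borel measure $\mu$ on $\R^n$ \emph{$\beta$-dimensional} (at scale $\delta$) if $\mu(B(x,\rho))\leq\rho^\beta$ for all $x$ and all $\rho\geq\delta$.

{\bf Notation.} Balls are closed, $S^\delta$ is the closed $\delta$-neighborhood of a set $S$, and $\ab S$ is its cardinality. We put $L=\log(2/\delta)$. Measures of arbitrary sets are outer measures. We write $A\lesssim B$ or $A=O(B)$ for $A\leq CB$, where $C$ may depend on the fixed parameters of the statement at hand, but never on $\delta$, on $m$, or on the sets, measures and functions involved.

\begin{teo}\label{main}
Let $1\leq\beta\leq n$ be real, $1\leq p\leq\infty$ and $\varepsilon>0$. Let $\sigma$ be a $(\beta-1)$-dimensional measure on $S^{n-1}$ and $\mu$ a $\beta$-dimensional measure on $\R^n$. Then
\[
\|\Kak f\|_{L^p(\sigma)}+\|\Nik f\|_{L^p(\mu)}\lesssim\delta^{-\frac{n-\min(p,\beta)}{p}-\varepsilon}\|f\|_{L^p(\R^n)}.
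\]
\end{teo}

The exponent is optimal for all $\beta$ and $p$. Indeed, let $\sigma$ be any Ahlfors regular measure of dimension $\beta-1$, and let $\mu$ be a suitable multiple of $d\rho\,d\sigma(\omega)$ on the cone $\{\rho\omega:1\leq\rho\leq2,\ \omega\in\operatorname{supp}\sigma\}$. The indicator of a $\delta$-ball centered on the cone shows that both operators have norm $\gtrsim\delta^{1-n/p}$. The indicator of the $\delta$-neighborhood of the cone shows that both have norm $\gtrsim\delta^{-(n-\beta)/p}$. In particular, for a regular set of directions the exponent depends on the set only through its dimension.

Theorem \ref{main} is a consequence of the following counting statement.

\begin{teo}\label{count}
Let $\beta\geq1$, $K\geq1$ and $\varepsilon>0$. Let $P\subset\R^n$ be finite, $X\subset B(0,K)$ and $m>0$. Suppose that for every $x\in X$ there are a vector $v_x$ with $\ab{v_x}\leq K$ and a $\delta$-separated set $T_x\subset[-1,1]$ with $\ab{T_x}\geq m$ such that
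\[
\dist(x+tv_x,P)\leq K\delta\qquad\text{for all }t\in T_x.
\]
Then every $\beta$-dimensional measure $\mu$ satisfies
\[
m^\beta\mu(X)\leq C\delta^{-\varepsilon}\ab P,
\]
where $C$ depends on $\beta,K,\varepsilon$ but not on $n$. For rational $\beta$, the factor $\delta^{-\varepsilon}$ can be replaced by $L^{2\beta+1}$.
\end{teo}

To compare this with the integer case, suppose that $k<\beta<k+1$ with $k\in\Z$ and that $\mu(X)$ is about $1$. Projecting to $\R^k$ and to $\R^{k+1}$ leads to the lower bounds $m^k$ and $m^{k+1}\delta^{k+1-\beta}$ for $\ab P$. Both fall short of $m^\beta$ by a power of $\delta$ whenever $m=\delta^{-\alpha}$ with $0<\alpha<1$.

Unlike the joints theorem, Theorem \ref{count} does not extend to algebraic curves. The parabolas $y=ax^2$, $1\leq a\leq2$, fill a region of the plane, and all of them pass within $O(\delta)$ of the same $\delta^{-1/2}$ points of $\delta\Z\times\{0\}$.

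\begin{cor}\label{haus}
Let $E\subset\R^n$ and $0<\alpha\leq1$. If $F$ is a union of lines, each of which meets $E$ in a set of Hausdorff dimension at least $\alpha$, then $\dim_HE\geq\alpha\dim_HF$.
\end{cor}

For $\alpha<1$ we do not claim that the corollary is sharp. The Furstenberg set problem in $\R^n$ (see \cite{Zh}) asks for a better bound, and we do not settle it.

\section{The case of grids}

We write $\R\subset\C=\R+\ii\R\subset\HH=\C+\jj\C$, and identify $\HH$ with $\R^4$. A smooth real function $u$ on an open subset of $\HH^D$ is \emph{plurisubharmonic} if $q\mapsto u(z+qa)$ is subharmonic in $q\in\HH$, where defined, for all $z,a\in\HH^D$. In that case
\[
(\tau_1,\dots,\tau_r)\mapsto u(z+\tau_1w_1+\dots+\tau_rw_r)
\]
is plurisubharmonic in $\HH^r$ for any $w_1,\dots,w_r\in\HH^D$.

The first lemma takes the place of the vanishing polynomial. We prove it in the last section.

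\begin{lemma}\label{interp}
Let $R\geq1$ and $0<\eta\leq R/2$, and let $S\subset B(0,R)\subset\HH^D$ be finite and nonempty. There is a smooth plurisubharmonic function $u\leq0$ on $B(0,2R)$ such that $u\leq-1$ on $S^\eta$ and
\[
\int_{B(0,2R)}\ab u\leq C_{D,R}\,\eta^2\ab S^{1/D}.
\]
\end{lemma}

The second is our Schwartz--Zippel lemma. It is essential that its conclusion involves $\lambda$, and not the density $\lambda^r$ of the grid.

\begin{lemma}\label{product}
Let $S_1,\dots,S_r$ be $\delta$-separated subsets of $[-1,1]+\ii[-1,1]\subset\HH$, each with at least $\lambda\delta^{-2}$ points, where $\lambda>0$. Let $w\leq0$ be smooth and plurisubharmonic near $B(0,4)^r\subset\HH^r$, with $w\leq-1$ on $S_1^\delta\times\dots\times S_r^\delta$. Then $w(0)\leq-c\lambda/L$, for an absolute constant $c>0$.
\end{lemma}

\begin{proof}
A ball of radius $\rho\geq\delta$ contains $O(\min(\rho,1)^2/\delta^2)$ points of $S_i$. Summing over dyadic $\rho$ we obtain
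\[
\sum_{\zeta\in S_i}\frac{\delta^2}{\ab{q-\zeta}^2}\leq C_0L\qquad\text{for }q\notin S_i^\delta,
\]
with $C_0$ absolute. Since $\lambda\lesssim1$, we can enlarge $C_0$ so that $b:=\lambda/(24C_0L)\leq1$. Fix $\tau^0\in\HH^r$ with $\ab{\tau^0_i}\leq1/4$ and $\tau_i^0\notin S_i$ for all $i$. By continuity it is enough to show that $w(\tau^0)\leq-b$.

Define
\[
h_i(q)=-\theta_i\sum_{\zeta\in S_i}\delta^2\Big(\frac1{\ab{q-\zeta}^2}-\frac14\Big),
\]
where $\theta_i$ is chosen so that $h_i(\tau^0_i)=-b$. We have $\ab{\tau_i^0-\zeta}^2\leq3$, so the sum is at least $\lambda/12$ at $\tau_i^0$, and $0<\theta_i\leq1/(2C_0L)$. The function $h_i$ is harmonic off $S_i$ and tends to $-\infty$ at $S_i$. Moreover
\begin{equation}\label{h}
h_i(q)\geq0\ \text{ if }\ab q=4,\qquad h_i(q)\geq-\tfrac12\ \text{ if }q\notin S_i^\delta.
\end{equation}
Let $\mathcal D$ be the compact set of $\tau\in B(0,4)^r$ such that $h_i(\tau_i)\geq-1$ for all $i$. It contains $\tau^0$. For $A>16$ and $\gamma>0$ put
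\[
\Phi(\tau)=h_1(\tau_1)+A\sum_{i=2}^r\big(h_i(\tau_i)-h_1(\tau_1)\big)^2,
\]
and let $\tau$ be a point where $w-\Phi+\gamma\ab{\,\cdot\,}^2$ attains its maximum on $\mathcal D$.

We claim that $\tau$ is not an interior point of $\mathcal D$. Regard $g_i=\nabla h_i(\tau_i)$ as a quaternion. For $a_i\in\HH$, the function $q\mapsto h_i(\tau_i+qa_i)$ is harmonic near $0$, and its gradient at $0$ is $g_i\bar a_i$. We can choose $a\neq0$ in $\HH^r$ so that these $r$ gradients coincide. If no $g_i$ vanishes, take $\bar a_i=g_i^{-1}$. If some $g_i$ vanishes, take that $a_i$ equal to $1$ and the others equal to $0$. On the line $\tau+qa$, each difference $h_i-h_1$ is then harmonic with zero gradient at $q=0$, so its square has zero Laplacian there. Hence $\Delta_q\Phi(\tau+qa)=0$ at $q=0$. The function being maximized therefore has Laplacian at least $8\gamma\ab a^2>0$ along this line at $q=0$, which proves the claim.

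It follows that $\ab{\tau_k}=4$ or $h_k(\tau_k)=-1$ for some $k$. We check that $w(\tau)-\Phi(\tau)\leq A^{-1/2}$. If $\ab{h_i-h_1}\geq A^{-1/2}$ for some $i$, then $\Phi\geq-1+1\geq w$. So assume that $\ab{h_i-h_1}<A^{-1/2}$ for all $i$. If $\ab{\tau_k}=4$, then \eqref{h} gives $\Phi\geq h_1\geq-A^{-1/2}$, while $w\leq0$. If $h_k=-1$, then every $h_i$ is at most $-1+2A^{-1/2}<-1/2$. By \eqref{h}, $\tau_i\in S_i^\delta$ for every $i$, and so $w\leq-1\leq\Phi$.

Comparing the values at $\tau^0$ and $\tau$ gives $w(\tau^0)+b\leq A^{-1/2}+16r\gamma$. Now let $\gamma\to0$ and $A\to\infty$.
\end{proof}

The third lemma says that a function which is small on average cannot be very negative near a large part of $\C^D$.

\begin{lemma}\label{trace}
Let $u\leq0$ be smooth and plurisubharmonic on $B(0,K+5)\subset\HH^D$, let $Z\subset\C^D\cap B(0,K)$ be measurable, and let $b>0$. Suppose that $u(z+\jj\zeta)\leq-b$ for all $z\in Z$ and all $\zeta\in\C^D$ with $\ab\zeta=\delta$. Then
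\[
b\vol_{2D}(Z)\lesssim L\int_{B(0,K+5)}\ab u.
\]
\end{lemma}

\begin{proof}
Let $\nu$ be the uniform probability measure on
\[
\{q_1+\jj q_2:q_1,q_2\in\C,\ \ab{q_1}\leq1/2,\ \ab{q_2}=\delta\}\subset\HH.
\]
A ball of radius $\rho$ has $\nu$-measure $O(\min(\rho^2,\rho^3/\delta))$. Thus $\int\ab{q-q'}^{-2}d\nu(q)\lesssim L$ for every $q'$. We first show that any smooth superharmonic function $g\geq0$ on $B(0,3)\subset\HH$ satisfies
\begin{equation}\label{harnack}
\int g\,d\nu\lesssim L\,g(q_0)\qquad\text{for }\ab{q_0}\leq2.
\end{equation}
By the Riesz decomposition, it suffices to consider nonnegative harmonic functions and the Green functions of the ball. For harmonic functions, and for Green functions with pole $\ab{q'}>5/2$, \eqref{harnack} follows from Harnack's inequality. A Green function with pole $\ab{q'}\leq5/2$ is $\lesssim\ab{q-q'}^{-2}$ everywhere and $\gtrsim1$ at $q_0$, so \eqref{harnack} holds for it too.

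Apply \eqref{harnack} to $g(q)=-u(z+qv)$, where $z,v\in\C^D$, $\ab z\leq K+1$ and $\ab v=1$. Averaging over $q_0=\jj s$, $1\leq s\leq2$, gives
\[
\int\ab{u(z+q_1v+\jj q_2v)}\,d\nu\lesssim L\int_1^2\ab{u(z+\jj sv)}\,ds.
\]
Integrate in $z$ and average in $v$. The left side becomes at least $b\vol_{2D}(Z)$, because $z+q_1v$ ranges over a set containing $Z$ and $\ab{q_2v}=\delta$. By polar coordinates, the right side becomes $O(L\int\ab u)$.
\end{proof}

Together the three lemmas give a Nikodym estimate for planes that carry grids. The vectors $w_i$ below need not be linearly independent.

\begin{prop}\label{grid}
Let $D,r$ be positive integers and $K\geq1$. Let $Q\subset\R^D$ be finite, $Y\subset B(0,K)\subset\R^D$ measurable and $m>0$. Suppose that for every $y\in Y$ there are $w_1,\dots,w_r\in\R^D$ of length at most $K$, and $\delta$-separated sets $T_1,\dots,T_r\subset[-1,1]$ with at least $m$ points each, such that
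\[
\dist(y+t_1w_1+\dots+t_rw_r,Q)\leq K\delta\qquad\text{for all }t\in T_1\times\dots\times T_r.
\]
Then $m^D\vol(Y)\leq C_{D,r,K}L^{2D}\ab Q$.
\end{prop}

\begin{proof}
We may assume that $\vol(Y)>0$ and, discarding unused points, that $Q\subset B(0,(r+2)K)$. Choose a set $\Gamma\subset B(0,1+rK)\subset\R^D$ of $O(\delta^{-D})$ points such that $\Gamma^\delta$ contains this ball. Let $u$ be given by Lemma \ref{interp} for
\[
S=Q+\ii\Gamma,\qquad\eta=((r+1)K+2)\delta,\qquad R=10(r+1)K.
\]
Then $\int\ab u\lesssim\delta^2(\delta^{-D}\ab Q)^{1/D}=\delta\ab Q^{1/D}$.

Fix $y\in Y$, with its vectors $w_i$ and sets $T_i$. Fix also $y'\in\R^D$ with $\ab{y'}\leq1$ and $\zeta\in\C^D$ with $\ab\zeta=\delta$, and put
\[
w(\tau)=u\Big(y+\ii y'+\jj\zeta+\sum_i\tau_iw_i\Big),\qquad S_i=T_i+\ii(\delta\Z\cap[-1,1]).
\]
If each $\tau_i$ is within $\delta$ of a point $t_i+\ii t_i'\in S_i$, then the argument of $u$ is within $(1+rK)\delta$ of
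\[
\Big(y+\sum t_iw_i\Big)+\ii\Big(y'+\sum t_i'w_i\Big),
\]
and this point is within $(K+1)\delta$ of $S$. Hence $w\leq-1$ on $\prod S_i^\delta$. Since $\ab{S_i}\geq m/\delta$, Lemma \ref{product} applies with $\lambda=m\delta$ and yields
\[
u(y+\ii y'+\jj\zeta)\leq-cm\delta/L.
\]
Lemma \ref{trace}, with $Z=Y+\ii B(0,1)$ and $K+1$ in place of $K$, now gives
\begin{equation}\label{weak}
m\vol(Y)\lesssim L^2\ab Q^{1/D}.
\end{equation}

To correct the power of $\vol(Y)$ we use random translations, as in \cite{EOT}. Let $J=\lceil1/\vol(Y)\rceil\lesssim1/\vol(Y)$, and choose $a_1,\dots,a_J$ independently and uniformly in $B(0,K+1)$. A given point of the unit ball lies in $Y+a_j$ with probability $\vol(Y)/\vol(B(0,K+1))$. So for some choice the set $\bigcup(Y+a_j)$ has volume $\gtrsim1$. This set and $\bigcup(Q+a_j)$ satisfy the hypothesis with $2K+1$ in place of $K$. Then \eqref{weak} gives $m\lesssim L^2(J\ab Q)^{1/D}$, which is the desired bound.
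\end{proof}

\section{The proof of Theorems \ref{main} and \ref{count}}

\begin{proof}[Proof of Theorem \ref{count}]
No constant in this proof depends on $n$. We begin with two reductions. Take a maximal $\delta$-separated subset $X'\subset X$, and split the union of the balls $B(x,\delta)$, $x\in X'$, into disjoint Borel pieces, one inside each ball. Move the mass of each piece to the center of its ball. The new measure has total mass at least $\mu(X)$, and it is $\beta$-dimensional after division by $2^\beta$. So we may assume that $X$ is finite and carries $\mu$, and that $\mu(X)>0$.

Next, if $1\leq\beta'\leq\beta$, then $K^{-\beta}\mu$ is $\beta'$-dimensional, and $m^{\beta-\beta'}\leq(3/\delta)^{\beta-\beta'}$. It is therefore enough to prove the logarithmic bound for $\beta=D/r$, with $D$ and $r$ positive integers.

For $x\in X$ and $t\in T_x$ write $x+tv_x=p_{x,t}+e_{x,t}$, where $p_{x,t}\in P$ and $\ab{e_{x,t}}\leq K\delta$. Let $G_1,\dots,G_r:\R^n\to\R^D$ be independent matrices with independent standard Gaussian entries, and define
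\[
G\mathbf x=G_1x_1+\dots+G_rx_r\qquad\text{for }\mathbf x=(x_1,\dots,x_r)\in(\R^n)^r.
\]
Put $K'=4\sqrt D\,K$. Let $X_i$ be the set of $x\in X$ such that $\ab{G_ix}\leq K'$, $\ab{G_iv_x}\leq K'$, and $\ab{G_ie_{x,t}}\leq K'\delta$ for at least half of the $t\in T_x$. For any vector $e$ we have $\mathbb E\ab{G_ie}^2=D\ab e^2$. Markov's inequality then shows that a given $x$ fails to be in $X_i$ with probability at most $\frac1{16}+\frac1{16}+\frac18=\frac14$. Consequently $\mu(X_i)\geq\mu(X)/2$ with probability at least $1/2$. By independence, this holds for all $i$ at once with probability at least $2^{-r}$.

We control the overlaps of the projection by Kaufman's energy argument \cite{Ka}. Let $\mu^r$ be the product measure on $X^r$, and let
\[
I=(\mu^r\times\mu^r)\{(\mathbf x,\mathbf y):\ab{G\mathbf x-G\mathbf y}\leq\delta\}.
\]
The vector $G(\mathbf x-\mathbf y)$ is distributed as $\ab{\mathbf x-\mathbf y}$ times a standard Gaussian vector in $\R^D$. So a pair is counted in $I$ with probability $\lesssim\min(1,\delta/\ab{\mathbf x-\mathbf y})^D$. A ball of radius $\rho\geq\delta$ has $\mu^r$-measure at most $\rho^{\beta r}=\rho^D$, and $X^r$ has diameter $O(1)$. Summing over dyadic distances gives $\mathbb EI\lesssim L\delta^D\mu(X)^r$. Using Markov's inequality once more, we can fix $G$ such that
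\[
I\lesssim L\delta^D\mu(X)^r\qquad\text{and}\qquad\mu(X_i)\geq\mu(X)/2\ \text{ for all }i.
\]

Let $Y$ be the closed $\delta$-neighborhood of $G(X_1\times\dots\times X_r)$. The function
\[
g=\sum_{\mathbf x\in X_1\times\dots\times X_r}\mu^r(\{\mathbf x\})\,1_{B(G\mathbf x,\delta/2)}
\]
is supported in $Y$ and satisfies $\int g\gtrsim\delta^D\mu(X)^r$ and $\int g^2\lesssim\delta^DI$. By the Cauchy--Schwarz inequality,
\[
\vol(Y)\gtrsim\mu(X)^r/L.
\]

Let $Q=G(P^r)$, so that $\ab Q\leq\ab P^r$. Given $y\in Y$, choose $\mathbf x\in\prod X_i$ with $\ab{y-G\mathbf x}\leq\delta$. Put $w_i=G_iv_{x_i}$, and let $T_i$ be the set of $t\in T_{x_i}$ with $\ab{G_ie_{x_i,t}}\leq K'\delta$. For $t\in\prod T_i$ we have
\[
y+\sum_it_iw_i=(y-G\mathbf x)+\sum_iG_ip_{x_i,t_i}+\sum_iG_ie_{x_i,t_i},
\]
which is within $(rK'+1)\delta$ of $Q$. So Proposition \ref{grid} applies, with $rK'+1$ and $m/2$ in place of $K$ and $m$. We obtain
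\[
m^D\mu(X)^r\lesssim L^{2D+1}\ab P^r,
\]
and the theorem follows on taking $r$-th roots.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Constants may now depend on $n$. Every tube lies in a ball $B(z,C)$ with $z\in\Z^n$, and these balls have bounded overlap. So we may assume that $f$ is supported in $B(0,C)$. Then $\Nik f$ is supported in a set of $\mu$-measure $O(1)$, and $\sigma$ has mass at most $1$. The cases $p=1$ and $p=\infty$ follow, since both maximal functions are $\lesssim\min(\delta^{1-n}\|f\|_1,\|f\|_\infty)$. By interpolation it remains to treat $p=\beta$.

Normalize $\|f\|_\beta=1$ and tile $\R^n$ by cubes of side $\delta$. For $j\geq0$, let $P_j$ be the set of centers of those cubes on which the average of $\ab f$ lies in $[2^j,2^{j+1})$. Then $\ab{P_j}\leq2^{-j\beta}\delta^{-n}$, so only $O(L)$ of the sets $P_j$ are nonempty. Let $M_j(x)$ be the largest number of these cubes that meet a single tube containing $x$. Define $M_j'(\omega)$ in the same way, using tubes parallel to $\omega$. Then
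\[
\Nik f\lesssim1+\delta\sum_j2^jM_j,\qquad\Kak f\lesssim1+\delta\sum_j2^jM_j'.
\]
We will show that for $m\geq1$,
\begin{equation}\label{level}
\mu\{M_j\geq m\}+\sigma\{M_j'\geq m\}\lesssim\delta^{-\varepsilon}m^{-\beta}\ab{P_j}.
\end{equation}
Since $M_j,M_j'\lesssim1/\delta$, summing over dyadic $m$ then bounds $\|M_j\|_{L^\beta(\mu)}$ and $\|M_j'\|_{L^\beta(\sigma)}$ by $O(L\delta^{-\varepsilon}2^{-j}\delta^{-n/\beta})$. Summing over $j$ gives the bound $O(L^2\delta^{1-n/\beta-\varepsilon})$, which suffices because $\varepsilon$ is arbitrary.

Suppose that a tube with center $a$ and direction $\omega$ meets $m$ of the cubes. Then $\ab a\lesssim1$, and the centers of the cubes have the form
\begin{equation}\label{centers}
a+\theta\omega+O(\delta),\qquad\ab\theta\lesssim1,
\end{equation}
with only $O(1)$ cubes for each interval of $\theta$ of length $\delta$. If the tube contains $x$, the same is true with $x$ in place of $a$. Taking $v_x$ to be a constant multiple of $\omega$, we find a $\delta$-separated set $T_x$ with $\gtrsim m$ elements as in Theorem \ref{count}. That theorem gives the first half of \eqref{level}.

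For the second half we view the tubes from far away, as in \cite{Ta}. Let $\mu_0$ be the image of $d\rho\,d\sigma(\omega)$, $1\leq\rho\leq2$, under $(\rho,\omega)\mapsto\rho\omega$. Let $\mu_1$ be its convolution with the uniform probability measure on $B(0,\delta)$. A ball of radius $s\geq\delta$ has $\mu_0$-measure $O(s^\beta)$, and so $\mu_1$ has density $O(\delta^{\beta-n})$. As $\beta\leq n$, it follows that $\mu_1(B(x,s))\lesssim s^\beta$ for all $s>0$. The set
\[
X=\{\rho\omega+\delta y:1\leq\rho\leq2,\ M_j'(\omega)\geq m,\ \ab y\leq1\}
\]
satisfies $\mu_1(X)\geq\sigma\{M_j'\geq m\}$. For $x=\rho\omega+\delta y\in X$, and $a,\theta$ as in \eqref{centers}, we have
\[
x+(1-\delta\theta/\rho)(\delta a-x)=\delta(a+\theta\omega)+O(\delta^2).
\]
This point is within $O(\delta^2)$ of the dilated set $\delta P_j$. Take $v_x=A(\delta a-x)$, for a large constant $A$. The parameters $t=(1-\delta\theta/\rho)/A$ lie in $[-1,1]$ and include a $\delta^2$-separated set with $\gtrsim m$ elements. Theorem \ref{count} at scale $\delta^2$, applied to $\delta P_j$ and a constant multiple of $\mu_1$ with $\varepsilon/2$ in place of $\varepsilon$, completes the proof of \eqref{level}.
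\end{proof}

\begin{proof}[Proof of Corollary \ref{haus}]
Write $\mathcal H^\beta_\infty$ for Hausdorff content. If $X$ satisfies the hypothesis of Theorem \ref{count}, then its closure does so with $K+1$ in place of $K$. Frostman's lemma \cite[Theorem 8.8]{Ma} provides a $\beta$-dimensional measure on the closure with mass $\gtrsim\mathcal H^\beta_\infty(X)$. Hence
\begin{equation}\label{content}
\mathcal H^\beta_\infty(X)\lesssim\delta^{-\varepsilon}m^{-\beta}\ab P.
\end{equation}
Assume that $F\neq\emptyset$, and take $\gamma>\dim_HE$, $0<\alpha'<\alpha$ and $\beta>\gamma/\alpha'$. For $K=1,2,\dots$, let $F_K$ be the set of $x\in B(0,K)$ that lie on a line $\ell$ with $\mathcal H^{\alpha'}_\infty(E\cap\ell\cap B(0,K))\geq1/K$. These sets cover $F$.

Given $j_0\geq1$, cover $E$ by balls $B(p,2^{-j})$, with $p\in P_j$, $j\geq j_0$ and $\ab{P_j}\leq2^{j\gamma}$. For each line $\ell$ as above there is a $j\geq j_0$ such that the balls of radius $2^{-j}$ contain a $2^{-j}$-separated subset of $\ell\cap B(0,K)$ with $\gtrsim2^{j\alpha'}/j^2$ points. Applying \eqref{content} for each $j$ gives
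\[
\mathcal H^\beta_\infty(F_K)\lesssim\sum_{j\geq j_0}j^{2\beta}2^{j(\varepsilon+\gamma-\alpha'\beta)}.
\]
For small $\varepsilon$ this tends to $0$ as $j_0\to\infty$. Thus $\dim_HF\leq\beta$, and we let $\beta$ decrease to $(\dim_HE)/\alpha$.
\end{proof}

\section{The proof of Lemma \ref{interp}}

Identify $\HH^D$ with $\R^{4D}$, and let $J_e$ be the matrix of left multiplication by $e\in\{1,\ii,\jj,\kk\}$. For a real symmetric matrix $M$ put
\[
\Pi(M)=\frac14\sum_eJ_e^TMJ_e.
\]
The Laplacian of $q\mapsto u(z+qa)$ at $0$ is $4\langle\Pi(\nabla^2u(z))a,a\rangle$. So $u$ is plurisubharmonic exactly when $\Pi(\nabla^2u)\geq0$.

The matrix $\Pi(M)$ commutes with every $J_e$. Its eigenvalues are therefore numbers $\lambda_1,\dots,\lambda_D$, each repeated four times. Let $s_k(M)$ be the $k$-th elementary symmetric function of $\lambda_1,\dots,\lambda_D$, with $s_0=1$. By Newton's identities, $s_k$ is a homogeneous polynomial of degree $k$ in $M$. We abbreviate $s_k(\nabla^2u)$ to $s_k[u]$. Up to a positive constant, $s_D[u]$ is the Moore determinant of the quaternionic Hessian of $u$. We use the following theorem.

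\medskip
\noindent{\bf Theorem} (Alesker \cite{Al}). {\it Let $B\subset\HH^D$ be a closed Euclidean ball and let $f\in C^\infty(B)$ be strictly positive. There is a plurisubharmonic function $u$, smooth up to the boundary, with $s_D[u]=f$ in $B$ and $u=0$ on $\partial B$.}
\medskip

We estimate this solution by the integration by parts that B\l ocki \cite{Bl} used for the complex equation.

\begin{lemma}\label{parts}
If $u$ is smooth and plurisubharmonic on $B=B(0,2R)\subset\HH^D$ and vanishes on $\partial B$, then $u\leq0$ and
\[
\int_B\ab u^D\leq D!\,(2R^2)^D\int_Bs_D[u].
\]
\end{lemma}

\begin{proof}
The function $u$ is subharmonic, so $u\leq0$. Fix $1\leq k\leq D$. Let $W(z)$ be the symmetric matrix defined by
\[
\operatorname{tr}(WN)=\frac d{dt}\Big|_{t=0}s_k(\nabla^2u(z)+tN)\qquad\text{for all symmetric }N.
\]
The $\lambda_i$ are nonnegative, and adding a matrix $N\geq0$ does not decrease them. Hence $W\geq0$. Taking $N=\nabla^2u$, and then $N$ equal to the identity, gives
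\[
\operatorname{tr}(W\nabla^2u)=k\,s_k[u],\qquad\operatorname{tr}W=(D-k+1)s_{k-1}[u].
\]

We check that $W$ is divergence free. For a vector $\xi$, the matrix $\Pi(\xi\xi^T)$ has rank at most $4$. So for every real $\lambda$ the polynomial
\[
\det\big(\lambda+\Pi(M+t\xi\xi^T)\big)=\Big(\sum_{l=0}^D\lambda^{D-l}s_l(M+t\xi\xi^T)\Big)^4
\]
has degree at most $4$ in $t$. It follows that $s_k(M+t\xi\xi^T)$ is affine in $t$. If $\mathcal B$ denotes the second differential of $s_k$ at $\nabla^2u(z)$, we conclude that $\mathcal B(\xi\xi^T,\xi\xi^T)=0$ for all $\xi$. Differentiating in $\xi$, in the direction of a vector $v$, gives
\begin{equation}\label{null}
\mathcal B(\xi v^T+v\xi^T,\xi\xi^T)=0.
\end{equation}
On the other hand, if $e_1,\dots,e_{4D}$ is the standard basis, then
\[
\operatorname{div}(Wv)(z)=\frac12\sum_l\mathcal B\big(e_lv^T+ve_l^T,\partial_l\nabla^2u(z)\big).
\]
The right side is linear in the symmetric tensor $\nabla^3u(z)$. By \eqref{null} it vanishes on the tensors $\xi\otimes\xi\otimes\xi$, and these span all symmetric $3$-tensors. So $\operatorname{div}(Wv)=0$.

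Therefore $\int_Bf\operatorname{tr}(W\nabla^2g)=\int_Bg\operatorname{tr}(W\nabla^2f)$ for smooth $f,g$ vanishing on $\partial B$. Put $j=D-k$, and take $f=(-u)^{j+1}$ and $g=(\ab z^2-4R^2)/2$. Then $-2R^2\leq g\leq0$, and $W\geq0$ implies
\[
\operatorname{tr}(W\nabla^2f)\geq-(j+1)k(-u)^js_k[u].
\]
We obtain
\[
\int_B(-u)^{j+1}s_{k-1}[u]\leq2R^2k\int_B(-u)^js_k[u].
\]
Combining these inequalities for $k=1,\dots,D$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{interp}]
For $a\in S$ let
\[
\varphi_a(z)=-\frac{\eta^2}{\eta^2+\ab{z-a}^2}.
\]
For a function of the form $g(\ab z^2)$, the numbers $\lambda_i$ are $2g'$, taken $D-1$ times, and $2g'+\ab z^2g''$. For $\varphi_a$ they are $2\eta^2/(\eta^2+\ab{z-a}^2)^2$ and $2\eta^4/(\eta^2+\ab{z-a}^2)^3$. Thus
\[
s_D[\varphi_a]=\frac{2^D\eta^{2D+2}}{(\eta^2+\ab{z-a}^2)^{2D+1}}>0,\qquad\int_{\HH^D}s_D[\varphi_a]=C_D\eta^{2D}.
\]
By Alesker's theorem there is a smooth plurisubharmonic function $u_0$ on $B=B(0,2R)$ which vanishes on $\partial B$ and satisfies
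\[
s_D[u_0]=2\sum_{a\in S}s_D[\varphi_a].
\]
Lemma \ref{parts} and H\"older's inequality give $u_0\leq0$ and $\int_B\ab{u_0}\leq C_{D,R}\,\eta^2\ab S^{1/D}$.

Fix $a\in S$. At an interior maximum of $u_0-\varphi_a$ we would have $0\leq\Pi(\nabla^2u_0)\leq\Pi(\nabla^2\varphi_a)$, and so $s_D[u_0]\leq s_D[\varphi_a]$, contrary to the equation. The maximum is therefore attained on $\partial B$, where $u_0-\varphi_a\leq\eta^2/R^2\leq1/4$. Since $\varphi_a\leq-1/2$ on $B(a,\eta)$, we have $u_0\leq-1/4$ on this ball. The function $u=4u_0$ has all the required properties.
\end{proof}

\end{document}
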